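\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Blow-up for granular gases]{Finite-time blow-up for the 3-D inelastic
Boltzmann equation and for granular hydrodynamics with degenerate dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A granular gas loses kinetic energy in its collisions and tends to form dense
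clusters. Whether its kinetic equation can develop a singularity from smooth
data of finite mass and energy has been an open question. For hard spheres in
three dimensions and every constant restitution coefficient $0\le e<1$, we prove
that it can. A spherically symmetric Schwartz solution blows up in finite time
whenever the gas in some ball has net inward momentum and an explicit,
scale-invariant largeness condition holds. At the blow-up time the mass density
or the energy density is unbounded. Moreover, the density of any spherically
symmetric weak solution with such data is at least as singular as $|x|^{-2}$ at
the origin, in an averaged sense. The obstacle is that the energy dissipation
controls the pressure $p$ only through $\rho^{1/2}p^{3/2}$, which degenerates at
vacuum. In a way that resembles the balance of degenerate and singular density weights used by
Duan, Xin and Zhu for the Navier--Stokes equations, we enlarge the conservation
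laws by a moment equation that carries the reciprocal weight $\rho^{-1/2}$. This
gives a pressure estimate free of $\rho$, too strong for the inflow to be
stopped. The same principle yields breakdown for the granular Navier--Stokes
equations with positive bulk viscosity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A dilute gas of identical inelastic hard spheres in $\R^3$ is described by the
inelastic Boltzmann equation
\begin{equation}\label{B}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0 .
\end{equation}
Here $F(t,x,v)\ge0$ is the density of particles with position $x\in\R^3$ and
velocity $v\in\R^3$ at time $t\geq 0$. Two particles with velocities $v,v_*$ that
collide in the direction $\omega\in\Sp$ leave with velocities
\begin{equation}\label{rule}
v'=v-\beta(z\cdot\omega)\omega,\quad v_*'=v_*+\beta(z\cdot\omega)\omega,
\qquad z=v-v_*,\quad \beta=\frac{1+e}2,
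\end{equation}
where the constant $e\in[0,1)$ is the restitution coefficient. The elastic case
would be $e=1$. The collision operator is $Q(f,g)=Q^+(f,g)-f\nu_g$, with
\begin{equation}\label{Q}
\begin{split}
\int Q^+(f,g)\varphi\,dv&=\iiint|z\cdot\omega|f(v)g(v_*)\varphi(v')\,d\omega\, dv_*\,dv,\\
\nu_g(v)&=2\pi\int|v-v_*|g(v_*)\,dv_* .
\end{split}
\end{equation}
By symmetry, $\int Q(F,F)\varphi\,dv$ equals
\begin{equation}\label{C}
\cC[\varphi]=\frac12\iiint|z\cdot\omega|F(v)F(v_*)
\big(\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)\big)\,d\omega\, dv_*\,dv .
\end{equation}
A collision preserves momentum and lowers $|v|^2+|v_*|^2$ by
$\frac{1-e^2}{2}(z\cdot\omega)^2$. Hence $\cC[1]=\cC[v_i]=0$ and
\begin{equation}\label{D}
\cC[|v|^2]=-\frac{\pi(1-e^2)}4\,\cD,\qquad
\cD(t,x)=\iint|v-v_*|^3F(v)F(v_*)\,dv_*\,dv .
\end{equation}

The following notation is used throughout. Integrals without a domain are over
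the whole space, $\cS$ is the Schwartz class on $\R^3_x\times\R^3_v$, and
\begin{gather*}
\jb v=(1+|v|^2)^{1/2},\quad B_r=\{|x|<r\},\quad
v_\parallel=\frac{x\cdot v}{|x|},\quad v_\perp=v-v_\parallel\frac x{|x|},\\
\rho=\int F\,dv,\qquad p=\int|v_\perp|^2F\,dv,\qquad q=\int|v_\perp|^3F\,dv,\\
\|f\|_k=\sup\jb v^k|f|,\qquad |f|_1=\int\jb v|f|\,dv .
\end{gather*}
The supremum is over $v$, or over $(x,v)$ when $f$ is regarded as a function of
both. We call $F$ \emph{spherically symmetric} if $F(t,Ox,Ov)=F(t,x,v)$ for all
$O\in SO(3)$.

Dense regions of a granular gas cool faster than their surroundings, lose
pressure, and attract more particles. This clustering mechanism is well known in
physics \cite{GZ,BP}. It raises a basic question: do smooth solutions of
\eqref{B} exist for all time, or can a cluster collapse? We refer to the surveys
\cite{Vi,CHMR} for background.

The spatially homogeneous problem is globally well-posed \cite{MMR}. With spatial
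dependence, global solutions were constructed by Alonso \cite{Al} near vacuum,
and by Alonso--Lods--Tristani \cite{ALT} near the homogeneous cooling state for
nearly elastic collisions; see also Tristani \cite{Tr} for a heated gas. For
one-dimensional models we mention Benedetto--Pulvirenti \cite{BePu} and the
pressureless limit of Jabin--Rey \cite{JR}. For large data, the theory of
DiPerna--Lions \cite{DL} does not apply, since there is no $H$-theorem.

The closest results on singularities concern other models. For the inviscid
hydrodynamic equations of granular gases, Fouxon--Meerson--Assaf--Livne
\cite{FMAL} found one-dimensional solutions whose density blows up, and Rozanova
\cite{Ro} proved loss of smoothness by integral moments. On the other hand, heat
conduction was found to arrest the blow-up in slow channel flows \cite{MFV}. For
the simplified kinetic equation of \cite{BCP}, Carrillo--Shu--Wang--Xu
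\cite{CSWX} constructed a blowing-up solution of infinite mass and studied the
case of finite mass numerically and heuristically. For elastic collisions,
blow-up was recently obtained from imploding Euler profiles, by Bedrossian et al.\
\cite{BCG} for the Landau equation and by Jiang--Shao--Wei--Zhang--Zhou
\cite{JSW} for the cut-off Boltzmann equation. Both works require very hard
potentials, beyond hard spheres. To our knowledge, no smooth solution of
\eqref{B} with finite mass and energy was known to blow up, for any value of $e$.

In spherical symmetry, an inflow can only be stopped by the force
$\int p/|x|\,dx$. One would like to show that inelastic cooling makes this force
small. The difficulty is that the cooling rate only bounds $p$ with a weight that
vanishes at vacuum:
\begin{equation}\label{degenerate}
\cD\ \ge\ \rho^{1/2}p^{3/2}.
\end{equation}
A hot and dilute core may thus have a large pressure and dissipate very little,
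and no lower bound for $\rho$ is available.

Our way around this has a parallel in the work of Duan--Xin--Zhu \cite{DXZ} on the full
compressible Navier--Stokes equations with degenerate viscosities and heat
conductivity. They choose the thermodynamic variables so that every degeneracy
appears as a power of $\rho$. They then arrange for the two competing operators
to carry reciprocal powers, one degenerate and one singular, and they enlarge the
system to propagate the singular quantities. Their aim is local existence. We use
none of their estimates, and we work in the variables $(\rho,p)$
for the opposite purpose. One additional moment equation controls
$\rho^{-1/2}p^{3/2}/|x|$, and together with \eqref{degenerate} it bounds $p$ with
no weight in $\rho$.

We work with two classes of solutions. For $F_0\ge0$, set
\[
M=\iint F_0\,dv\,dx,\qquad E=\iint|v|^2F_0\,dv\,dx .
\]

\begin{definition}\label{def}
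Let $F_0\ge0$ with $M+E<\infty$, and let $T>0$.
\begin{enumerate}
\item A \emph{regular solution} on $[0,T]$ is a nonnegative
$F\in C^1([0,T];\cS)$ that solves \eqref{B}.
\item A \emph{weak solution} on $[0,T]$ is a nonnegative measurable $F$ such
that, for every $t\in[0,T]$, one has $\iint F(t)\le M$,
\begin{equation}\label{energy}
\iint|v|^2F(t)+\frac{\pi(1-e^2)}4\int_0^t\!\!\int\cD\le E,
\end{equation}
and, for every $\varphi\in C_c^\infty(\R^6)$,
\begin{equation}\label{weak}
\iint\varphi F(t)-\iint\varphi F_0
=\int_0^t\!\!\iint v\cdot\nabla_x\varphi\,F+\int_0^t\!\!\int\cC[\varphi(x,\cdot)].
\end{equation}
\end{enumerate}
\end{definition}

\begin{remark}
The last integral in \eqref{weak} converges absolutely by \eqref{energy} and
Lemma \ref{inc}. By \eqref{D}, every regular solution is a weak solution.
\end{remark}

For $R>0$, the inward momentum of the gas initially in $B_R$ is
\[
J=-\int_{B_R}\int v_\parallel F_0\,dv\,dx .
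\]
We will assume that, for some $R>0$,
\begin{equation}\label{cond}
J>0\qquad\text{and}\qquad (1-e)^2J^4\ge C_0R^2ME^2,
\end{equation}
where $C_0$ is an absolute constant fixed in \S\ref{s4}. The main result is the
following.

\begin{theorem}\label{th1}
Let $0\le e<1$ and $0\le F_0\in\cS$.
\begin{enumerate}
\item Problem \eqref{B} has a unique regular solution on a maximal interval
$[0,T_*)$, with $T_*>0$. If $T_*<\infty$, then
\begin{equation}\label{crit}
\int_0^{T_*}\sup_{x\in\R^3}\int\jb vF(t,x,v)\,dv\,dt=\infty .
\end{equation}
\item If $F_0$ is spherically symmetric and satisfies \eqref{cond}, then
\[
T_*\le\frac{4RM}{J}<\infty .
\]
In particular, $\int(1+|v|^2)F\,dv$ is unbounded on $[0,T_*)\times\R^3$.
\end{enumerate}
\end{theorem}

The two sides of the inequality in \eqref{cond} are homogeneous of degrees four
and three in $F_0$. This gives at once:

\begin{corollary}\label{cor}
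Let $0\le e<1$, and let $0\le G\in\cS$ be spherically symmetric, with net inward
momentum in some ball $B_R$. Then the regular solution with $F_0=\lambda G$ blows
up for all large $\lambda$, by a time that does not depend on $\lambda$.
\end{corollary}

\begin{remark}
An example is $F_0=\lambda\exp(-|x|^2-|x+v|^2)$. For $e=1$ and every $\lambda$,
this datum has the global solution $F_0(x-tv,v)$, which is a local Maxwellian at
all times. For every $e<1$ it leads to blow-up when $\lambda$ is large. The
singularity is therefore caused by inelasticity.
\end{remark}

\begin{remark}
For a cloud of radius $R$ whose inward speed is comparable to its root mean
square speed, \eqref{cond} asks that $(1-e)^2M/R^2$ be large. The number $M/R^2$
is the radius measured in mean free paths. Some largeness is necessary, in view
of the global solutions of \cite{Al}. Both \eqref{B} and \eqref{cond} are
invariant under $F\mapsto\ell F(\ell t,\ell x,v)$, $R\mapsto R/\ell$. Hence there
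are blowing-up solutions with arbitrarily small mass and energy, and others with
arbitrarily small $\sup F_0$.
\end{remark}

The second result shows that passing to weak solutions does not remove the
singularity. It needs neither smoothness of the data nor uniqueness.

\begin{theorem}\label{th2}
Let $0\le e<1$, let $F_0\ge0$ satisfy $M+E<\infty$ and \eqref{cond}, and put
$T=4RM/J$. Every spherically symmetric weak solution on $[0,T]$ satisfies
\begin{equation}\label{conc}
\liminf_{r\to0}\ \frac1r\int_0^T\!\!\int_{B_r}\rho\,dx\,dt\ \ge\
\frac{(1-e)^2J^3}{C_0E^2}.
\end{equation}
In particular, $\rho\notin L^1(0,T;L^{3/2}(B_r))$ for any $r>0$.
\end{theorem}

\begin{remark}
The proof uses the collision operator only through \eqref{energy} and
\eqref{incr}. It therefore also applies, with $1-e$ replaced by $1$, to the
three-dimensional version of the model of \cite{BCP},
\[
\partial_tF+v\cdot\nabla_xF=\dv_v\big(F\,((|v|v)*_vF)\big).
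\]
Indeed, for this model
$\cC[\varphi]=-\frac12\iint|z|z\cdot(\nabla\varphi(v)-\nabla\varphi(v_*))F(v)F(v_*)$,
so that $\cC[|v|^2]=-\cD$ and \eqref{incr} holds.
\end{remark}

Finally, we turn to the hydrodynamic description. It consists of the equations of
\cite{DXZ} with the hard-sphere transport coefficients, proportional to
$\theta^{1/2}$, and Haff's cooling term \cite{Ha}:
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u)+\nabla P=\dv\T,\\
&c_v\rho(\theta_t+u\cdot\nabla\theta)+P\dv u
=\dv(\alpha_3\theta^{1/2}\nabla\theta)+\T:\nabla u-\Lambda\rho^2\theta^{3/2}.
\end{aligned}\right.
\end{equation}
Here $u$ is the velocity, $\theta$ the temperature, $P=\rho\theta$,
$D(u)=\frac12(\nabla u+\nabla u^\top)$, and
\[
\T=\theta^{1/2}\big(2\alpha_1D(u)+\alpha_2\dv u\,\mathbb I_3\big).
\]
We pose \eqref{NS} in the unit ball $B_1$ with a wall that absorbs heat:
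\begin{equation}\label{BC}
u=0,\qquad\partial_n\theta+h\theta=0\qquad\text{on }\partial B_1 .
\end{equation}
A \emph{classical solution} on $[0,T]$ has $\rho\ge0$ and $\theta>0$, with
$\rho$, $u$, $\theta$, their first derivatives, $\nabla^2u$ and $\nabla^2\theta$
continuous on $[0,T]\times\overline{B_1}$. It is \emph{spherically symmetric} if
$\rho,\theta$ are radial and $u$ is a radial multiple of $x$. Put
\begin{gather*}
M_1=\int_{B_1}\rho_0,\qquad
E_1=\int_{B_1}\rho_0\Big(\frac{|u_0|^2}2+c_v\theta_0\Big),\qquad
J_1=-\int_{B_1}(1-|x|)\rho_0u_0\cdot\frac x{|x|}.
\end{gather*}

\begin{theorem}\label{th3}
Let $c_v,\alpha_1,\alpha_3,\Lambda,h>0$ and $2\alpha_1+3\alpha_2>0$. There is a
constant $C_1$, depending only on these parameters, with the following property.
If $J_1>0$ and $J_1^4>C_1M_1E_1^2$, then \eqref{NS}--\eqref{BC} has no
spherically symmetric classical solution on $[0,M_1/J_1]$ with initial data
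$(\rho_0,u_0,\theta_0)$.
\end{theorem}

If $J_1>0$, the hypothesis holds after multiplying $\rho_0$ by a large constant.
The initial density may be bounded away from zero.

\begin{remark}
We list what is not proved here. Spherical symmetry and a constant $e<1$ are used
in an essential way, and nothing is claimed for elastic hard spheres. We do not
determine the profile or the location of the first singularity in Theorem
\ref{th1}, or whether $\rho$ itself is unbounded already at $T_*$. Theorem
\ref{th2} does not assert that weak solutions exist beyond $T_*$. Theorem
\ref{th3} does not cover zero bulk viscosity.
\end{remark}

The paper is arranged as follows. \S\ref{s2} explains the strategy. \S\ref{s3}
proves local well-posedness and the criterion \eqref{crit}. \S\ref{s4} proves
Theorem \ref{th2} and completes the proof of Theorem \ref{th1}. Theorem \ref{th3}
is proved in \S\ref{s5}. Four elementary lemmas are collected in the appendix.

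\section{Main strategy}\label{s2}

The computations in this section are formal. They are justified in
\S\ref{s4}--\S\ref{s5}.

\subsection{An enlarged system of moment equations}
Conservation of mass and momentum gives
\begin{equation}\label{vir}
\frac d{dt}\iint|x|F=\iint v_\parallel F,\qquad
\frac d{dt}\iint v_\parallel F=\int\frac p{|x|}\,dx .
\end{equation}
If the radial momentum is initially negative and the last integral stays small,
then $\iint|x|F$ becomes negative, which is absurd. Arguments of this type go
back to Sideris \cite{Si} and Xin \cite{Xi} for compressible fluids. The task is
to estimate the force $\int p/|x|$.

To this end we add to \eqref{vir} and \eqref{energy} the equation for a moment
that collisions do not conserve:
\begin{equation}\label{third}
\frac d{dt}\iint v_\parallel|v|F
=\iint\frac{|v||v_\perp|^2}{|x|}F+\int\cC[v_\parallel|v|]\,dx .
\end{equation}
Multipliers of this kind are those of the moment lemmas of Perthame \cite{Pe} and
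Lions--Perthame \cite{LP}. For elastic collisions the energy gives no control of
the last term. For $e<1$ it does. The function $v_\parallel|v|$ has bounded
second derivatives in $v$, so that $|\cC[v_\parallel|v|]|\le C\cD$, and $\cD$ is
integrable by \eqref{energy}.

\subsection{Balancing the degenerate and the singular weight}
In spherical symmetry the mean velocity is radial, so $v_\perp$ is purely
thermal. In the variables $(\rho,p)$, the laws \eqref{energy} and \eqref{third}
then control
\[
\underbrace{\rho^{1/2}p^{3/2}}_{\text{degenerate at vacuum}}\qquad\text{and}\qquad
\underbrace{\rho^{-1/2}p^{3/2}|x|^{-1}}_{\text{singular at vacuum}}
\]
in $L^1_{t,x}$, both by $CE/(1-e)$. Their geometric mean $p^{3/2}|x|^{-1/2}$ does
not contain $\rho$. Since $|x|^{-2}$ is locally integrable in three dimensions,
H\"older's inequality gives
\[
\int_0^T\!\!\int_{B_R}\frac p{|x|}\le C\Big(\frac E{1-e}\Big)^{2/3}(RT)^{1/3}.
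\]
For $F_0=\lambda G$ this impulse is $O(\lambda^{2/3})$, while the inward momentum
is of order $\lambda$.

For \eqref{NS}, the cooling term is a multiple of $\rho^{1/2}P^{3/2}$ and the
viscosities are multiples of $\rho^{-1/2}P^{1/2}$. The weights are again
reciprocal. The role of \eqref{third} is played by an additional equation for a
concave function of $\theta$.

\section{Local-in-time well-posedness}\label{s3}

Here we prove part (1) of Theorem \ref{th1}. No symmetry is assumed. We use
polynomial weights, as in the work of Arkeryd \cite{Ar} on the homogeneous
elastic equation. This is what allows us to exclude a breakdown caused only by a
loss of decay in $v$. Constants in this section may depend on $e$.

\subsection{Estimates for the gain term}

\begin{lemma}\label{gain}
Let $k\ge13$, and let $f,g$ be functions of $v$. Then
\begin{equation}\label{g0}
\|Q^+(f,g)\|_k\le C_k\|f\|_{k+1}\|g\|_{k+1},\qquad
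\|f\nu_g\|_k\le C\|f\|_{k+1}\|g\|_{13}.
\end{equation}
If $f\ge0$, then also
\begin{align}
\jb v^kQ^+(f,f)&\le\|f\|_k\big(\tfrac12\nu_f+C_k|f|_1\big),\label{g1}\\
\jb v^k\big(|Q^+(f,g)|+|Q^+(g,f)|\big)&\le\|g\|_k\big(\tfrac12\nu_f+C_k\|f\|_{k+1}\big).\label{g2}
\end{align}
\end{lemma}

\begin{proof}
We use the two formulas of Lemma \ref{rep}. In both, $a$ is the incoming velocity
of the first argument of $Q^+$. Write $Q^+=Q_1+Q_2$, where $Q_1$ is the part with
$2\jb a\ge\jb v$ and $Q_2$ is the rest. We claim that
\begin{equation}\label{g3}
\jb v^k\max\big\{|Q_1(g,f)|,\,|Q_2(f,g)|\big\}
\le\|g\|_k\big(\tfrac14\nu_{|f|}+C_k|f|_1\big).
\end{equation}
Each of the two terms on the left is at most $\|g\|_k\int K_i(v,y)|f(y)|\,dy$,
with the kernels $K_1,K_2$ given below. It suffices to show that
\begin{equation}\label{g4}
K_i(v,y)\le C_k|v-y|\quad\text{for all }v,y,\qquad
\limsup_{\jb y/|v|\to0}\frac{K_i(v,y)}{|v-y|}<\frac\pi2 .
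\end{equation}
Indeed, there is then $\eta>0$ such that $K_i\le\frac\pi2|v-y|$ when
$\jb y\le\eta|v|$, and $K_i\le C_k\jb y$ otherwise.

\textbf{Step 1:} The kernel $K_1$. Formula \eqref{rep1} gives
\[
K_1(v,y)=\frac1{(1-\beta)^2}\int_{\Sp}|(v-y)\cdot\omega|
\frac{\jb v^k}{\jb a^k}\mathbf 1_{\{2\jb a\ge\jb v\}}\,d\omega,
\]
where $a=v+\frac\beta{1-\beta}((v-y)\cdot\omega)\omega$. The first bound in
\eqref{g4} is clear. Put $c=(1-\beta)^{-2}-1\ge3$. As $\jb y/|v|\to0$,
\[
\frac{\jb a^2}{\jb v^2}-\Big(1+c\frac{(v\cdot\omega)^2}{|v|^2}\Big)\to0
\]
uniformly in $\omega$. Hence $K_1/|v-y|$ tends to
\[
2\pi(1+c)\int_0^1(1+cs)^{-k/2}\,ds\le\frac{4\pi(1+c)}{c(k-2)}
\le\frac{16\pi}{33}<\frac\pi2 .
\]

\textbf{Step 2:} The kernel $K_2$. The integral of $\jb\cdot^{-k}$ over a plane
at distance $d$ from the origin is $\frac{2\pi}{k-2}\jb d^{2-k}$. Thus
\eqref{rep2} gives
\[
K_2(v,y)=\frac{4\pi}{\beta^2(k-2)}\frac{\jb v^k\jb d^{2-k}}{|v-y|}
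\mathbf 1_{\{2\jb y<\jb v\}},\qquad
d=\Big|\frac{v\cdot(v-y)}{|v-y|}+\frac{1-\beta}\beta|v-y|\Big| .
\]
On the support of $K_2$ we have $|v|\ge1$ and $|y|\le|v|/2$. Therefore
$|v-y|\ge|v|/2$ and $d\ge|v|/3$, which gives the first bound in \eqref{g4}. As
$\jb y/|v|\to0$, we have $d/|v|\to1/\beta$. Hence $K_2/|v-y|$ tends to
$4\pi\beta^{k-4}/(k-2)<\pi/2$. This proves \eqref{g3}.

\textbf{Step 3:} Conclusion. Taking $g=f$ in \eqref{g3} gives \eqref{g1}. Next,
$\nu_{|g|}\le2\pi\jb v|g|_1$ and $|g|_1\le C\|g\|_{13}$. These give the second
bound in \eqref{g0}. Using \eqref{g3} with $k+1$ in place of $k$ and with $f,g$
exchanged, we also get
\[
\jb v^k\big(|Q_1(f,g)|+|Q_2(g,f)|\big)\le C_k\|f\|_{k+1}\|g\|_{13}.
\]
This and the same bound with $f,g$ exchanged give the first bound in \eqref{g0}.
Adding it to \eqref{g3} gives \eqref{g2}.
\end{proof}

Let $D=\partial_t+v\cdot\nabla_x$, and let $\Gamma^\alpha$ denote a product of
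$|\alpha|$ of the vector fields $\partial_{x_i}$ and
$\partial_{v_i}+t\partial_{x_i}$. These commute with $D$. Since the collision
rule is invariant under translations in $v$, the Leibniz rule for $\Gamma^\alpha$
holds for $Q^+(f,g)$, and $\Gamma^\alpha\nu_g=\nu_{\Gamma^\alpha g}$. By
\eqref{g0}, the maps $Q^+$ and $Q$ are continuous from $\cS\times\cS$ to $\cS$.

\subsection{Approximate solutions and uniform estimates}
Assume $F_0\ne0$. Set $F^0=0$, and define $F^{n+1}$ by
\begin{equation}\label{iter}
DF^{n+1}+\nu_{F^n}F^{n+1}=Q^+(F^n,F^n),\qquad F^{n+1}|_{t=0}=F_0 .
\end{equation}
Integration along straight lines shows inductively that each $F^n$ is
nonnegative and belongs to $C^1([0,\infty);\cS)$.

\begin{lemma}\label{unif}
There is $c_1>0$, depending only on $e$, such that with $T_1=c_1/\|F_0\|_{14}$
the sequence $F^n$ is bounded in $C([0,T_1];\cS)$, and
$\|F^n(t)\|_{14}\le4\|F_0\|_{14}$ on $[0,T_1]$.
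\end{lemma}

\begin{proof}
Let $X_k^n(t)=\sup_{s\le t}\|F^n(s)\|_k$. By \eqref{g1} and Lemma \ref{damp}(1),
\begin{equation}\label{tame}
X_k^{n+1}(t)\le\|F_0\|_k+\frac12X_k^n(t)
+C_k\int_0^t\Big(\sup_x|F^n(s,x,\cdot)|_1\Big)X_k^n(s)\,ds
\end{equation}
for $k\ge13$. Since $|F^n|_1\le CX^n_{14}$, induction gives
$X_{14}^n(T_1)\le4\|F_0\|_{14}$ if $c_1$ is small. Then \eqref{tame} and Lemma
\ref{damp}(2) bound $X_k^n(T_1)$ uniformly in $n$, for every $k\ge13$.

Now let $g^n=\jb x^j\Gamma^\alpha F^n$. We show by induction on $j+|\alpha|$ that
$\|g^n\|_k$ is bounded on $[0,T_1]$ uniformly in $n$, for every $k\ge13$. The
case $j+|\alpha|=0$ has just been treated. If $\alpha\ne0$, then
\[
Dg^{n+1}+\nu_{F^n}g^{n+1}
=Q^+(F^n,g^n)+Q^+(g^n,F^n)-F^{n+1}\nu_{g^n}+S^n .
\]
If $\alpha=0$, the right side is $Q^+(F^n,g^n)+S^n$. In both cases $S^n$ is a
linear combination of $(v\cdot\nabla_x\jb x^j)\Gamma^\alpha F^{n+1}$ and of terms
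\[
\jb x^jQ^+(\Gamma^{\alpha'}F^n,\Gamma^{\alpha''}F^n),\qquad
\jb x^j\,\Gamma^{\alpha'}F^{n+1}\,\nu_{\Gamma^{\alpha''}F^n},
\qquad|\alpha'|,|\alpha''|<|\alpha| .
\]
By \eqref{g0} and the induction hypothesis, $\|S^n\|_k$ is uniformly bounded. Put
$Y^n(t)=\sup_{s\le t}\|g^n(s)\|_k$. Then \eqref{g0}, \eqref{g2} and Lemma
\ref{damp}(1) yield
\[
Y^{n+1}(t)\le C+\frac12Y^n(t)+C\int_0^tY^n(s)\,ds\qquad(0\le t\le T_1),
\]
with $C$ independent of $n$. Lemma \ref{damp}(2) completes the induction.
\end{proof}

\subsection{The proof of Theorem \ref{th1}(1)}

\begin{proof}
\textbf{Step 1:} Existence. Let $g^n=F^n-F^{n-1}$ and
$f=\frac12(F^n+F^{n-1})\ge0$. Subtracting two consecutive equations \eqref{iter}
gives
\begin{equation}\label{diff}
Dg^{n+1}+\nu_fg^{n+1}
=Q^+(f,g^n)+Q^+(g^n,f)-\tfrac12(F^{n+1}+F^n)\nu_{g^n},
\end{equation}
and $g^{n+1}(0)=0$ for $n\ge1$. By \eqref{g0}, \eqref{g2} and Lemmas \ref{unif}
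and \ref{damp}(1),
\[
\sup_{[0,T_1]}\|g^{n+1}\|_{13}\le\Big(\frac12+Cc_1\Big)\sup_{[0,T_1]}\|g^n\|_{13}.
\]
After decreasing $c_1$, the sequence $F^n$ converges uniformly. By Lemma
\ref{unif} and interpolation, it converges in $C([0,T_1];\cS)$. The limit is a
regular solution.

\textbf{Step 2:} Uniqueness. Let $g$ be the difference and $f$ the mean of two
regular solutions. Then $Dg+\nu_fg=Q^+(f,g)+Q^+(g,f)-f\nu_g$. As in Step 1,
$Y(t)=\sup_{s\le t}\|g(s)\|_{13}$ satisfies
$Y(t)\le\frac12Y(t)+C\int_0^tY$. Hence $Y=0$.

\textbf{Step 3:} Continuation. Suppose that $T_*<\infty$ and that the integral in
\eqref{crit} is finite. The proof of \eqref{tame} applies with $F$ in place of
both $F^n$ and $F^{n+1}$. By Gronwall's inequality, $\|F(t)\|_{14}$ is bounded on
$[0,T_*)$. The existence time in Step 1 depends only on this norm, so the
solution extends beyond $T_*$. This is a contradiction.
\end{proof}

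\section{Formation of singularities}\label{s4}

In this section $F$ is a weak solution on $[0,T]$, and $C$ denotes absolute
constants, in particular independent of $e$. By \eqref{energy},
\begin{equation}\label{dis}
\int_0^T\!\!\int\cD\,dx\,dt\le\frac{CE}{1-e}.
\end{equation}
Fix $\chi\in C_c^\infty(\R^3)$ with $0\le\chi\le1$ and $\chi=1$ near the origin.

\subsection{Admissible test functions}

\begin{lemma}\label{test}
Let $a(x)$ be bounded and Lipschitz. Then \eqref{weak} holds for
$\varphi=a(x)b(v)$ whenever $b\in C^1_c(\R^3)$ has a Lipschitz gradient. It also
holds for $b=1$ and for $b=v_i$, without the collision term.
\end{lemma}

\begin{proof}
For the first statement, replace $a$ by $a\chi(x/L)$ and mollify both factors.
Remove the mollification, and then let $L\to\infty$. The terms linear in $F$
converge by dominated convergence. So does the collision term, by Lemma \ref{inc}
and \eqref{dis}.

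For the second statement, apply the first to $b\chi(v/N)$ with $N\ge1$. The
gradient of this function has Lipschitz constant at most $C/N$. By Lemma
\ref{inc} and \eqref{dis}, the collision term tends to zero as $N\to\infty$. The
other terms converge because mass and energy are bounded.
\end{proof}

\subsection{The singular weighted estimate}
The next lemma is the rigorous form of \eqref{third}. It needs no symmetry.

\begin{lemma}\label{mor}
For every $r>0$,
\begin{equation}\label{mor1}
\int_0^T\!\!\int\frac q{|x|}\,dx\,dt
+\frac1r\int_0^T\!\!\int_{B_r}\!\int|v|^3F\,dv\,dx\,dt\le\frac{CE}{1-e}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi=(|x|^2+r^2)^{1/2}$ and
$\varphi=(\nabla\psi(x)\cdot v)\,|v|\,\chi(v/N)$. This is a sum of three test
functions allowed by Lemma \ref{test}. We have $|\varphi|\le|v|^2$. By scaling,
$\nabla_v\varphi$ is Lipschitz in $v$ with an absolute constant. Moreover,
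\[
v\cdot\nabla_x\varphi
=\frac{|x|^2|v_\perp|^2+r^2|v|^2}{(|x|^2+r^2)^{3/2}}\,|v|\,\chi(v/N)\ge0 .
\]
By \eqref{weak}, \eqref{energy}, Lemma \ref{inc} and \eqref{dis},
\[
\int_0^T\!\!\iint v\cdot\nabla_x\varphi\,F
\le2E+C\int_0^T\!\!\int\cD\le\frac{CE}{1-e}.
\]
Letting $N\to\infty$ and using Fatou's lemma, we obtain
\[
\int_0^T\!\!\iint\frac{|x|^2|v_\perp|^2+r^2|v|^2}{(|x|^2+r^2)^{3/2}}\,|v|F
\le\frac{CE}{1-e}.
\]
On $B_r$ the fraction is at least $|v|^2/(2^{3/2}r)$, which bounds the second
term in \eqref{mor1}. The first is bounded by letting $r\to0$, with Fatou's lemma
and $|v|\ge|v_\perp|$.
\end{proof}

\subsection{A pressure estimate free of the density}

\begin{lemma}\label{press}
If $F$ is spherically symmetric, then for every $R>0$
\begin{equation}\label{press1}
\int_0^T\!\!\int\frac{p^{3/2}}{|x|^{1/2}}\le\frac{CE}{1-e},\qquad
\int_0^T\!\!\int_{B_R}\frac p{|x|}\le C\Big(\frac E{1-e}\Big)^{2/3}(RT)^{1/3}.
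\end{equation}
\end{lemma}

\begin{proof}
At almost every $(t,x)$ with $\rho>0$, the symmetry forces the mean velocity
$u=\rho^{-1}\int vF\,dv$ to be parallel to $x$. Jensen's inequality gives
\[
\int|v-v_*|^3F(v_*)\,dv_*\ge\rho|v-u|^3\ge\rho|v_\perp|^3,
\]
so that $\cD\ge\rho q$. By H\"older's inequality, $p\le\rho^{1/3}q^{2/3}$. Thus
\[
\cD\ge\rho^{1/2}p^{3/2},\qquad q\ge\rho^{-1/2}p^{3/2},\qquad
\text{and hence}\qquad p^3\le\cD\,q .
\]
The last inequality also holds where $\rho=0$. It follows that
\[
\frac{p^{3/2}}{|x|^{1/2}}\le\frac12\Big(\cD+\frac q{|x|}\Big),
\]
and the first bound in \eqref{press1} follows from \eqref{dis} and \eqref{mor1}.
For the second, H\"older's inequality gives
\[
\int_0^T\!\!\int_{B_R}\frac p{|x|}
\le\Big(\int_0^T\!\!\int\frac{p^{3/2}}{|x|^{1/2}}\Big)^{2/3}
\Big(T\int_{B_R}\frac{dx}{|x|^2}\Big)^{1/3},
\]
and the last integral equals $4\pi R$.
\end{proof}

\subsection{The proofs of Theorems \ref{th2} and \ref{th1}(2)}

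\begin{proof}[Proof of Theorem \ref{th2}]
\textbf{Step 1:} The impulse of the pressure is small. Let
\[
A=\int_0^T\!\!\int_{B_R}\frac p{|x|},\qquad
Z(r)=\frac1r\int_0^T\!\!\int_{B_r}\!\int|v|^2F .
\]
Since $T=4RM/J$, Lemma \ref{press} and \eqref{cond} give
\[
A^3\le\frac{CE^2R^2M}{(1-e)^2J}\le\frac C{C_0}J^3 .
\]
We take $C_0$ so large that $A\le J/4$.

\textbf{Step 2:} A localized virial inequality. For $0<r<R/2$, let
$\psi(x)=\Psi(|x|)$, where
\[
\Psi(0)=0,\qquad\Psi'(s)=\min\Big\{\frac sr,\ 1,\ \frac{(R-s)_+}r\Big\}.
\]
Then $0\le\psi\le R$, and $\nabla\psi$ is bounded and Lipschitz. Since
$\Psi''=1/r$ on $(0,r)$ and $\Psi''\le0$ elsewhere, almost everywhere
\[
v\cdot\nabla^2\psi\,v=\Psi''v_\parallel^2+\frac{\Psi'}{|x|}|v_\perp|^2
\le\frac{|v|^2}r\mathbf 1_{B_r}+\frac{|v_\perp|^2}{|x|}\mathbf 1_{B_R}.
\]
Put $J(r)=-\iint\nabla\psi\cdot v\,F_0$. By dominated convergence, $J(r)\to J$ as
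$r\to0$. Lemma \ref{test} with $\varphi=\nabla\psi\cdot v$ gives
\[
\iint\nabla\psi\cdot v\,F(t)\le-J(r)+A+Z(r)\qquad(0\le t\le T).
\]
The same lemma with $\varphi=\psi$ then gives
\[
0\le\iint\psi F(T)\le RM+T\big(-J(r)+A+Z(r)\big).
\]
Since $RM/T=J/4$ and $A\le J/4$, we conclude that
\begin{equation}\label{Z}
\liminf_{r\to0}Z(r)\ge\frac J2 .
\end{equation}

\textbf{Step 3:} Concentration of the density. By H\"older's inequality and Lemma
\ref{mor},
\[
Z(r)^3\le\Big(\frac{CE}{1-e}\Big)^2\ \frac1r\int_0^T\!\!\int_{B_r}\rho .
\]
Together with \eqref{Z}, this proves \eqref{conc} for $C_0$ large enough.
Finally, $r^{-1}\int_{B_r}\rho\le C\|\rho\|_{L^{3/2}(B_r)}$. If $\rho$ belonged
to $L^1(0,T;L^{3/2}(B_{r_0}))$ for some $r_0>0$, the left side of \eqref{conc}
would vanish by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}(2)]
Equation \eqref{B} is invariant under rotations. By uniqueness, the regular
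solution is spherically symmetric. If $T_*>4RM/J$, it is a weak solution on
$[0,4RM/J]$ with bounded density, which contradicts Theorem \ref{th2}. So
$T_*\le4RM/J$. The last assertion follows from \eqref{crit} and
$\jb v\le1+|v|^2$.
\end{proof}

\section{Breakdown for the hydrodynamic equations}\label{s5}

Suppose that $(\rho,u,\theta)$ is a spherically symmetric classical solution of
\eqref{NS}--\eqref{BC} on $[0,T]$. In this section spatial integrals are over
$B_1$, and $C$ depends only on the parameters in Theorem \ref{th3}.

\subsection{The degenerate and the singular estimate}

\begin{lemma}\label{ns1}
One has $c_v\int\rho\theta(t)\le E_1$ for $0\le t\le T$, and
\begin{equation}\label{ns1e}
\int_0^T\!\!\int\Big(\frac{P^2+|\T|^2}{\theta^{1/2}}+|P\dv u|\Big)
+\int_0^T\!\!\int_{\partial B_1}\theta^{3/2}\le CE_1 .
\end{equation}
\end{lemma}

\begin{proof}
The total energy satisfies
\[
\frac d{dt}\int\rho\Big(\frac{|u|^2}2+c_v\theta\Big)
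+\Lambda\int\rho^2\theta^{3/2}+\alpha_3h\int_{\partial B_1}\theta^{3/2}=0 .
\]
This bounds $\int\rho\theta$, the boundary term, and the integral of
$P^2\theta^{-1/2}=\rho^2\theta^{3/2}$. The kinetic energy satisfies
\[
\frac d{dt}\int\frac{\rho|u|^2}2+\int\T:\nabla u=\int P\dv u .
\]
Since $\alpha_1>0$ and $2\alpha_1+3\alpha_2>0$, we have
$\theta^{1/2}|D(u)|^2\le C\,\T:\nabla u$. By Young's inequality,
\[
|P\dv u|\le\tfrac12\,\T:\nabla u+CP^2\theta^{-1/2}.
\]
Hence $\int_0^T\!\int\T:\nabla u\le CE_1$. As
$|\T|^2\theta^{-1/2}\le C\,\T:\nabla u$, this proves \eqref{ns1e}.
\end{proof}

The next estimate uses a concave function of the temperature as a multiplier, a
standard device for heat-conducting fluids \cite{Fe}.

\begin{lemma}\label{ns2}
One has
\[
\int_0^T\!\!\int\frac{\theta^{1/2}}{|x|^2}\le CE_1^{1/3}T^{2/3}.
\]
\end{lemma}

\begin{proof}
For $K>0$, let $H(\theta)=K\log(1+\theta/K)$. Then $0\le H\le\theta$ and
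$0\le H'\le1$. Multiplying the temperature equation by $H'(\theta)$ and
integrating, we find
\begin{align*}
c_v\frac d{dt}\int\rho H(\theta)
={}&\alpha_3\int\frac{K\theta^{1/2}|\nabla\theta|^2}{(K+\theta)^2}
-\alpha_3h\int_{\partial B_1}H'(\theta)\theta^{3/2}\\
&+\int H'(\theta)\big(\T:\nabla u-P\dv u-\Lambda\rho^2\theta^{3/2}\big).
\end{align*}
Since $\T:\nabla u\ge0$, Lemma \ref{ns1} yields
\[
\int_0^T\!\!\int\frac{\theta^{1/2}|\nabla\theta|^2}{(K+\theta)^2}\le\frac{CE_1}K .
\]
The function $w=(\theta^{1/4}-K^{1/4})_+$ satisfies
\[
|\nabla w|^2\le\frac{\theta^{1/2}|\nabla\theta|^2}{4(K+\theta)^2},\qquad
w^2\le\frac{\theta^{3/2}}K,\qquad\theta^{1/2}\le2K^{1/2}+2w^2 .
\]
Lemma \ref{hardy} and the boundary term in \eqref{ns1e} now give
\[
\int_0^T\!\!\int\frac{\theta^{1/2}}{|x|^2}\le C\Big(K^{1/2}T+\frac{E_1}K\Big).
\]
We choose $K=(E_1/T)^{2/3}$.
\end{proof}

\subsection{The proof of Theorem \ref{th3}}

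\begin{proof}
Suppose that the solution exists up to $T=M_1/J_1$. By the Cauchy--Schwarz
inequality and Lemmas \ref{ns1}--\ref{ns2},
\begin{equation}\label{ns3}
\int_0^T\!\!\int\frac{P+|\T|}{|x|}\le CE_1^{2/3}T^{1/3}.
\end{equation}
Let $\psi=|x|-|x|^2/2$, so that $0\le\psi\le1/2$ in $B_1$. The field
$\nabla\psi=(1-|x|)x/|x|$ is bounded, belongs to $W^{1,1}(B_1)$, and vanishes on
$\partial B_1$. Moreover $|\nabla^2\psi|\le C/|x|$, and
$u\cdot\nabla^2\psi\,u=-|u|^2$ because $u$ is parallel to $x$. Therefore
\begin{align*}
\frac d{dt}\int\rho\psi&=\int\rho u\cdot\nabla\psi,\\
\frac d{dt}\int\rho u\cdot\nabla\psi
&=\int(\rho u\otimes u+P\,\mathbb I_3-\T):\nabla^2\psi
\le C\int\frac{P+|\T|}{|x|}.
\end{align*}
Integrating twice and using \eqref{ns3}, we get
\[
0\le\frac{M_1}2+T\big(-J_1+CE_1^{2/3}T^{1/3}\big).
\]
With $T=M_1/J_1$, this says that $J_1/2\le CE_1^{2/3}(M_1/J_1)^{1/3}$. Thus
$J_1^4\le C_1M_1E_1^2$ for a suitable $C_1$, contrary to the hypothesis.
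\end{proof}

\appendix
\section{Some basic lemmas}

The first lemma expresses the conservation of momentum in a collision.

\begin{lemma}\label{inc}
If $\varphi\in C^1(\R^3)$ and $\nabla\varphi$ has Lipschitz constant $L$, then
\[
|\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)|\le L|v-v_*|^2,
\]
and consequently
\begin{equation}\label{incr}
|\cC[\varphi]|\le\pi L\,\cD .
\end{equation}
\end{lemma}

\begin{proof}
Put $\zeta=\beta(z\cdot\omega)\omega$. The increment equals
\[
\int_0^1\zeta\cdot\big(\nabla\varphi(v_*+s\zeta)-\nabla\varphi(v-\zeta+s\zeta)\big)\,ds .
\]
The two arguments differ by $z-\zeta$, and both $|\zeta|$ and $|z-\zeta|$ are at
most $|z|$. For \eqref{incr}, use $\int_{\Sp}|z\cdot\omega|\,d\omega=2\pi|z|$.
\end{proof}

The second lemma gives two pointwise formulas for the gain term. Formula
\eqref{rep2} is the inelastic form of Carleman's representation.

\begin{lemma}\label{rep}
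Let $\frac12\le\beta<1$. With $a=v+\frac\beta{1-\beta}((v-b)\cdot\omega)\omega$,
\begin{equation}\label{rep1}
Q^+(f,g)(v)=\frac1{(1-\beta)^2}\int g(b)\int_{\Sp}|(v-b)\cdot\omega|f(a)\,d\omega\,db .
\end{equation}
If $\Pi_{v,a}$ is the plane through $a+(v-a)/\beta$ orthogonal to $v-a$, then
\begin{equation}\label{rep2}
Q^+(f,g)(v)=\frac2{\beta^2}\int\frac{f(a)}{|v-a|}\Big(\int_{\Pi_{v,a}}g\Big)\,da .
\end{equation}
The two expressions remain equal when a bounded function of $(a,v)$ is inserted
in both integrands.
\end{lemma}

\begin{proof}
In \eqref{Q}, call the incoming velocities $a,b$, and let
$v=a-\beta((a-b)\cdot\omega)\omega$ be the outgoing one. For fixed $(b,\omega)$,
the map $a\mapsto v$ has Jacobian $1-\beta$, and
$(v-b)\cdot\omega=(1-\beta)(a-b)\cdot\omega$. This gives \eqref{rep1}.

For fixed $(a,\omega)$, write $b=a+s\omega+y$ with $s\in\R$ and $y\perp\omega$.
Then $v=a+\beta s\omega$ and $|(a-b)\cdot\omega|=|s|=|v-a|/\beta$. The map
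$(s,\omega)\mapsto v$ is two-to-one, with $dv=\beta|v-a|^2\,ds\,d\omega$. This
gives \eqref{rep2}. A function of $(a,v)$ can be carried through both changes of
variables.
\end{proof}

\begin{lemma}\label{damp}
{\rm(1)} Let $\sigma(t,x,v)\ge0$ be continuous. Suppose that
$|Dg+\sigma g|\le\frac12\sigma Y(t)+W(t)$, where $Y\ge0$ is nondecreasing and
$W\ge0$. Then
\[
\sup_{x,v}|g(t)|\le\sup_{x,v}|g(0)|+\frac12Y(t)+\int_0^tW .
\]
{\rm(2)} Let $a,b\ge0$. If $Y^0=0$ and
$0\le Y^{n+1}(t)\le a+\frac12Y^n(t)+b\int_0^tY^n$ for all $n$, then
$Y^n(t)\le4a\exp(4bt)$.
\end{lemma}

\begin{proof}
For (1), integrate along straight lines and use
$\int_0^t\sigma(s)\exp(-\int_s^t\sigma)\,ds\le1$. Part (2) follows by induction.
\end{proof}

The last lemma is Hardy's inequality with a boundary term.

\begin{lemma}\label{hardy}
For every Lipschitz function $w$ on the unit ball of $\R^3$,
\[
\int_{B_1}\frac{w^2}{|x|^2}\le4\int_{B_1}|\nabla w|^2+2\int_{\partial B_1}w^2 .
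\]
\end{lemma}

\begin{proof}
Since $\dv(x/|x|^2)=|x|^{-2}$, the left side equals
\[
\int_{\partial B_1}w^2-2\int_{B_1}\frac{w\,x\cdot\nabla w}{|x|^2}.
\]
The claim follows from Young's inequality.
\end{proof}

\end{document}
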